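\documentclass[12pt]{llncs}
\usepackage{amsmath,amssymb,fullpage,mathptmx}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Bx}{\operatorname{Box}}

\begin{document}
\title{Planar local rules implement every effective subshift\\ at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\thispagestyle{plain}

\begin{abstract}
We show that the simulation theorem for effectively closed subshifts survives thermal noise. For every nonempty one-dimensional effectively closed subshift there is a finite-range interaction on $\Z^2$ whose equilibrium states, at all low temperatures, display in their columns exactly the invariant measures of the subshift. The proof combines a fixed-point tile set, in which secret sharing hides each level from the fluctuations of the previous one, with a self-repairing memory.
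\end{abstract}

\section{Introduction}

Fix a finite alphabet $A$ and a \emph{local rule} $R$, that is, a finite list of finite patterns that are prohibited in configurations $\Z^2\to A$. In symbolic dynamics the prohibition is absolute. In statistical mechanics each prohibited pattern only costs one unit of energy. A probability measure on configurations is a \emph{Gibbs measure} at inverse temperature $\beta$ if, given the letters outside a finite set, each way of filling this set has probability proportional to $e^{-\beta H}$, where $H$ counts the prohibited patterns that meet the set~\cite{georgii}. Translation invariant Gibbs measures are the equilibrium states of the rule. Their typical configurations break the rule at a positive density of places and contain every finite pattern.

A subshift $S\subset B^\Z$ is \emph{effectively closed} if it consists of all sequences that avoid some enumerable set of forbidden strings. The simulation theorem says that every such $S$ can be enforced by a planar local rule: after a letter-to-letter map $\pi\colon A\to B$, the configurations that obey the rule have constant columns, and their rows are exactly the elements of $S$. Hochman~\cite{hochman} proved this with one more dimension. The planar version is due to Durand, Romashchenko and Shen~\cite{source} and to Aubrun and Sablik~\cite{as}.

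Do local rules keep this power at positive temperature? Columns can no longer be constant, so we ask for a clear majority. Fix $\eta\in(0,1/2)$. A configuration $C$ \emph{displays} a sequence $s\in B^\Z$ if, for every $i$, the set of $t\in\Z$ with $\pi(C(i,t))\ne s_i$ has upper density at most $\eta$.

\begin{theorem}\label{main}
For every nonempty effectively closed subshift $S\subset B^\Z$ there are $A$, $R$ and $\pi$ such that the following holds for every $\eta\in(0,1/2)$ and all sufficiently large $\beta$.
\begin{itemize}
\item[\textup{(a)}] Under every translation invariant Gibbs measure, almost every configuration displays a sequence from $S$.
\item[\textup{(b)}] For every $s\in S$ there is a Gibbs measure under which almost every configuration displays $s$.
\item[\textup{(c)}] Every shift invariant probability measure on $S$ is the law of the displayed sequence under some translation invariant Gibbs measure.
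\end{itemize}
\end{theorem}

The dimension is optimal, since a one-dimensional rule has only one Gibbs measure. Note that the temperature is fixed while all the infinitely many forbidden strings are excluded with probability one. Particular choices of $S$ give the following.

\begin{corollary}\label{cor}
Each of the following holds, at all low temperatures, for a suitable planar local rule.
\begin{itemize}
\item[\textup{(i)}] No extremal Gibbs measure is periodic, and every equilibrium state has as a factor the circle rotation by a prescribed computable irrational angle.
\item[\textup{(ii)}] Every ergodic stationary process with values in $B$ is displayed by an ergodic equilibrium state.
\item[\textup{(iii)}] No equilibrium state is computable.
\end{itemize}
\end{corollary}

Item (i) shows why the theorem cannot be easy: it contains the existence of a planar quasicrystal with finite-range interactions at positive temperature, an old question discussed in~\cite{enter}. For Robinson's tiles Mi\c{e}kisz~\cite{miekisz} obtained periodic states whose period grows as the temperature falls. Non-periodic Gibbs states were constructed in dimension three with interactions of infinite range~\cite{emz}, and recently in dimension four with finite range, by Mi\c{e}kisz and Taati~\cite{mt}.

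Simulation has been used before to control Gibbs measures in the limit $\beta\to\infty$, see~\cite{ch,gst}. Aperiodic tile sets that withstand independent errors were given in~\cite{long,gs}. There the sparseness of errors is an assumption; for a Gibbs measure it is the main thing to be proved.

The closest precursor of (b) and (c) is the one-dimensional automaton of G\'acs~\cite{gacs}, which stores information in spite of noise. Space-time laws of noisy automata are Gibbs measures~\cite{gklm}; this is also the route taken in~\cite{mt}. Such results start from a prepared configuration and do not describe all equilibrium states, so they do not give (a). We borrow from G\'acs the use of colonies, of repeated computations and of codes with small redundancy, and from Tsirelson~\cite{tsirelson} the simplification that comes from an external clock. The hiding gadget below adapts a protocol of Feige, Kilian and Naor~\cite{fkn}, in the spirit of private circuits~\cite{isw}. Renormalization of contour models goes back to~\cite{gkk}. The fixed-point technique is that of~\cite{long,source}, and we assume that the reader knows its basic form.

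\section{The idea of the construction}\label{sec:idea}

A configuration has two layers $x$ and $y$. The first, the \emph{skeleton}, consists of Wang tiles from a set $\tau_0$. The second, the \emph{memory}, takes values in a finite set $Y$. The rule $R$ prohibits two kinds of \emph{defects}. A \emph{mismatch} is an edge on which two adjacent tiles have different colors. An \emph{error} is a site $v$ where
\[
y_{v+e_2}\ne f(y_{v-e_1},y_v,y_{v+e_1},x_v)
\]
for a fixed function $f$. This form is dictated by three obstacles to heating the construction of~\cite{source}.

\begin{itemize}
\item Different macro-tiles admit different small defects, so they have different free energies. The difference may grow like the area, whereas a wrong macro-tile costs at most its perimeter. Nothing then protects the high levels of the hierarchy.
\item The same effect would favor some sequences of $S$ over others. Part (c) requires an exact tie at every low temperature.
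\item A mechanism that treats all stored sequences equally cannot punish those containing a forbidden string.
\end{itemize}

We remove the first obstacle by splitting the data of every macro-tile into random shares, so that a small defect learns nothing about them. This leads to an exact renormalization and shows that mismatches are as sparse as independent ones (Sections~\ref{sec:tiles}--\ref{sec:sparse}). The second obstacle is removed by the form of the rule. The weights of the possible values of $y_{v+e_2}$ always have the same sum, so the memory is a noisy automaton that reads the skeleton and exerts no force on it. As for the third, this automaton repairs forbidden strings instead of punishing them (Sections~\ref{sec:memory}--\ref{sec:complete}). The inequalities between parameters are checked in Section~\ref{sec:adjust}.

Distances are measured in the maximum norm, and $[D]_r$ denotes the closed $r$-neighborhood of a set or a site $D$.

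\section{A tile set that keeps secrets}\label{sec:tiles}

An array of tiles is \emph{legal} if it has no mismatches. Let $c$ be a large integer and
\[
M=2^{20},\quad N_j=2^{c+\lfloor j/4\rfloor},\quad L_j=N_0\cdots N_{j-1},\quad g_j=N_j/(16M),\quad P_j=2^{(c+j)^3}.
\]
We define tile sets $\tau_j,\rho_j,\sigma_j$ for $j\ge0$. A tile of $\tau_{j+1}$ is represented by a \emph{macro-tile} of $g_j\times g_j$ tiles of $\sigma_j$. A tile of $\sigma_j$ is represented by a \emph{gadget} of $16\times16$ tiles of $\rho_j$. A tile of $\rho_j$ is represented by a \emph{block} of $M\times M$ tiles of $\tau_j$.

Every tile has a \emph{label}: a pair of coordinates modulo $P_j$ for $\tau_j$, modulo $P_j/M$ for $\rho_j$, and modulo $P_j/(16M)$ for $\sigma_j$. The left and bottom colors contain the label. The right and top colors contain it with the respective coordinate increased by one. The label of a tile equals its position in the block, gadget or macro-tile plus $M$, $16$ or $g_j$ times the label of the represented tile. Thus labels cut a legal array into blocks, gadgets and macro-tiles in a unique way.

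\paragraph{Macro-tiles.}
Each side of a $\sigma_j$-tile also carries a \emph{secret} from a fixed group $V=(\Z/2)^d$. For each label there is a nonempty set $\Theta\subset V^4$ of allowed quadruples of secrets. These sets describe the usual layout~\cite{long,source}. The middle of each side of a macro-tile carries a bit string. Wires bring the four strings to the first row of a computation zone, whose side is a fixed fraction of $g_j$. The zone holds an accepting space-time diagram of a fixed deterministic universal machine, and all unused secrets are zero. The rest of the first row is prescribed by the labels. It contains a program, the numbers $c$ and $j$, and the quotient of the corner label by $g_j$. The program accepts if the four strings are the colors of a $\tau_{j+1}$-tile whose label is congruent to this quotient modulo $P_j/N_j$. The group $V$ depends only on the universal machine.

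\paragraph{Gadgets.}
List the set $\Theta$ for the given label as $t_0,\dots,t_{r-1}$, and number the positions of a gadget by $\{0,\dots,15\}^2$. Draw the square with corners $(4,4)$ and $(11,11)$. Its bottom side transmits a table $\varphi\colon\Z/r\to V^4$, its left side transmits another such table $\psi$, and its two other sides transmit the same index $i\in\Z/r$. The corner $(4,4)$ checks that $\varphi+\psi$ is a cyclic shift of the list $(t_0,\dots,t_{r-1})$. The corner $(11,4)$ \emph{emits} $\varphi(i)$, the corner $(4,11)$ emits $\psi(i)$, and all other positions emit zero.

In addition, every unit edge carries a \emph{flow}. On inner edges it is an element of $V^4$. On border edges it is an element of $V$, called a \emph{share}, and it is counted as an element of $V^4$ by placing it in the coordinate assigned to that side of the gadget. Each position checks that its four flows add up to what it emits. Border colors consist of labels and shares only.

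Define the secret of a side as the sum of its $16$ shares. Adding up all the checks, we see that the four secrets form the element $\varphi(i)+\psi(i)$ of $\Theta$. Conversely, fix any shares whose sums form an element of $\Theta$. Then $i$ and $\varphi$ are arbitrary and determine $\psi$, and the inner flows can be chosen in $|V^4|^{225}$ ways. The number of gadgets with these shares therefore depends only on $r$. We put on one inner edge a dummy variable with a suitable range, so that this number is the same for all $r$.

\paragraph{Blocks.}
A $\tau_j$-tile is a $\rho_j$-tile together with a position in the block. Inner edges of the block carry the whole $\rho_j$-tile, and border edges carry the color of the corresponding side.

\medskip
Colors of $\tau_j$ have $O((c+j)^3)$ bits. Given the program, membership in $\tau_j$ is decidable in time polynomial in $c+j$ and the length of the program. By Kleene's theorem some program performs the required test for the tile sets built from its own text. For large $c$ its computation fits into the zone at every level, so the macro-tiles of $\sigma_j$ correspond bijectively to the tiles of $\tau_{j+1}$, and they match exactly when these tiles do.

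A legal $\tau_j$-array that represents a tile or an array of $\rho_j$, $\sigma_j$ or $\tau_{j+1}$ is called a \emph{filling} of it. The construction has two immediate properties.
\begin{itemize}
\item[(F1)] Each color of $\tau_{j+1}$ is represented by $q_j=|V|^{15g_j}$ sequences of $\tau_j$-colors. For any such representations of its four sides, a $\tau_{j+1}$-tile has the same number $Q_j\ge1$ of fillings. In particular, all our tile sets have arbitrarily large legal arrays.
\item[(F2)] The bottom color of a $\tau_{j+1}$-tile can be computed from the colors along the bottom of its filling, even if fewer than $M/2$ of them are wrong: take majorities in blocks and add the shares.
\end{itemize}

\begin{lemma}\label{hiding}
Take a legal rectangular $\sigma_j$-array, a uniformly random filling of it, and a fixed window of $2\times2$ blocks. The distribution of the contents of the window depends only on the labels of the array, and not on its secrets.
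\end{lemma}

\begin{proof}
Within one gadget the window meets at most two adjacent sides of the drawn square. So it sees at most one of the pairs $(\varphi,\psi)$, $(\varphi,i)$, $(\psi,i)$, and this pair determines whatever is emitted inside the window. Given the secrets, the last two pairs are uniformly distributed. In the first pair, $\varphi$ and the cyclic shift are uniform and independent. Hence for any two elements of $\Theta$ there is a bijection between the corresponding triples $(\varphi,\psi,i)$ that preserves the visible pair.

Now take two arrays with the same labels, and a filling of the first one. Apply these bijections in all gadgets. On each side of each $\sigma_j$-tile, add the difference of the two secrets to one fixed share that does not touch the window. In every gadget the changes of emitted values and shares add up to zero and occur outside the window. The positions of the gadget outside the window form a connected graph, so a unique change of flows along a fixed spanning tree of this graph restores all the checks. We obtain a bijection between the fillings of the two arrays that leaves the window intact.\qed
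\end{proof}

\section{Decoding and patching}

In this section and the next we fix $j$ and write $L=L_j$, $L'=L_{j+1}$ and $G=16ML$. We may assume $L'\ge100G$.

A \emph{packing} of level $j$ is a set of disjoint $L\times L$ squares, in the plane or in a large torus, each carrying a tile of $\tau_j$. The squares need not lie on a common grid. A square is \emph{good} if it is the center of a legal $3\times3$ array of squares of the packing. A site not covered by a good square is a \emph{fault}. If a rectangle has no faults, the squares that meet it form a legal array.

We decode a packing $\xi$ as follows. An $ML\times ML$ square with a $\rho_j$-tile is a \emph{candidate} if more than half of the squares of its filling belong to $\xi$. Discard every candidate that overlaps another one. The complete gadgets formed by the remaining candidates give a set $\zeta(\xi)$ of $G\times G$ squares carrying $\sigma_j$-tiles. The complete macro-tiles in $\zeta(\xi)$ give a packing $\Dec\xi$ of level $j+1$. In both cases the squares are disjoint, because the label of any part determines the position of the whole.

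\begin{lemma}\label{exact}
Whether a given square belongs to $\zeta(\xi)$ or to $\Dec\xi$ depends only on the part of $\xi$ within distance $ML$ of it. If there are no faults within this distance, the square belongs there exactly when $\xi$ contains a filling of it. If $\xi$ has no faults in $[u]_{5L'/2}$, then $u$ is not a fault of $\Dec\xi$.
\end{lemma}

\begin{proof}
A square of $\xi$ belongs to the filling of only one possible block. In a region without faults the candidates are therefore the blocks of the legal array, and they do not overlap. All three claims follow.\qed
\end{proof}

\begin{lemma}\label{patch}
Suppose that all faults of $\xi$ in $[v]_{9G}$ lie in $[v]_{8L}$. Then there is a unique packing $\xi^\circ$ that has no faults in $[v]_{9G}$ and differs from $\xi$ only by squares inside $[v]_{8L}$. Moreover, $\zeta(\xi^\circ)=\zeta(\xi)$.
\end{lemma}

\begin{proof}
The squares meeting the annulus $[v]_{9G}\setminus[v]_{8L}$ are good, so they lie on one grid and have consistent labels. The grid positions they surround form a hole of size at most $17\times17$. A block remains connected after the hole is removed, so its remaining squares carry the same $\rho_j$-tile. Adjacent blocks still touch outside the hole, so their tiles match. Hence the hole has exactly one legal completion. The packings $\xi$ and $\xi^\circ$ each have at most $17^2<M^2/2$ squares in the hole, so they have the same candidates.\qed
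\end{proof}

\section{Summing out one level}\label{sec:rg}

We now work on the torus $(\Z/n)^2$. Split a set $D$ of sites into \emph{components} by joining sites at distance at most $30L$. A \emph{model} of level $j$ and size $\varepsilon$ assigns a complex number $w(\gamma,\xi)$ to every nonempty set $\gamma$ with one component and every packing $\xi$. We require that $|w(\gamma,\xi)|\le\varepsilon^{|\gamma|}$ and that $w(\gamma,\xi)$ depend only on the squares meeting $[\gamma]_{12L}$. The \emph{weight} of a packing is
\[
W(\xi)=\sum_D\ \prod_{\gamma\text{ component of }D}w(\gamma,\xi),
\]
where $D$ runs over all sets such that $[D]_{4L}$ contains every fault of $\xi$. A model need not be translation invariant.

\begin{lemma}\label{rg}
Put $K_j=\exp(C_0(3/2)^j)$, where $C_0$ is a large enough constant. Let $n\ge100L'$, and let $w$ be a model of level $j$ and size $\varepsilon\le1/K_j$. Then there are a model $w'$ of level $j+1$ and size $K_j\varepsilon^2$, and numbers $\lambda(\Delta)$ with $|\lambda(\Delta)|\le K_j\varepsilon$, such that for every packing $\xi'$ of level $j+1$
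\begin{equation}\label{eq:rg}
\sum_{\Dec\xi=\xi'}W(\xi)=(Q_jq_j^2)^{n^2/L'^2}\exp\Big(\sum_{\Delta\in\xi'}\lambda(\Delta)\Big)\,W'(\xi').
\end{equation}
The number $\lambda(\Delta)$ depends only on the position and label of the square $\Delta$ and on the functions $w(\{v\},\cdot)$ with $v\in\Delta$. The function $w'(\gamma',\cdot)$ depends only on the functions $w(\gamma,\cdot)$ with $\gamma\subset[\gamma']_{10L'}$. The construction commutes with translations, is analytic in $w$, and takes real data to real data and zero to zero.
\end{lemma}

\begin{proof}
Call a quantity \emph{moderate} if it is at most $\exp(O((3/2)^j))$. The number $L'$ is moderate. So is the number of packings in a box of side $20L'$, which is at most $(L^2|\tau_j|+1)^{400N_j^2}$.

\smallskip\noindent\emph{Step 1: the mean weight of a small defect.}
Let $\xi^\circ$ have no faults near $v$. Let $b_v(\xi^\circ)$ be the sum of $w(\{v\},\xi)$ over all $\xi$ that differ from $\xi^\circ$ only by squares inside $[v]_{8L}$ and whose faults in $[v]_{10L}$ lie in $[v]_{4L}$. This number depends only on the squares of $\xi^\circ$ meeting $[v]_{12L}$, hence on a window of $2\times2$ blocks.

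Suppose that $v$ is covered by a square of $\zeta=\zeta(\xi)$. Take any legal $3\times3$ array of $\sigma_j$-tiles whose center has the position and label of this square, and let $a_v(\zeta)$ be the average of $b_v$ over its fillings. By Lemma~\ref{hiding} the choice of the array does not matter. If $v$ is not covered, put $a_v(\zeta)=0$. In all cases $|a_v|$ is at most $\varepsilon$ times a moderate factor. For $\Delta\in\Dec\xi$ put
\[
\lambda(\Delta)=-\sum_{v\in\Delta}\log(1-a_v(\zeta)).
\]
This number has the stated properties.

\smallskip\noindent\emph{Step 2: cancellation.}
Multiply $W(\xi)$ by $\prod_v(1-a_v(\zeta))^{-1}$ and by
\[
\prod_v(1-a_v(\zeta))=\sum_C\prod_{v\in C}(-a_v(\zeta)).
\]
Call the elements of $D$ and of $C$ \emph{marks} of two kinds; a site may hold one of each. A mark is \emph{isolated} if there is no other mark within distance $10G$. We claim that, for fixed $\zeta$, the terms with an isolated mark cancel after summation over $\xi$.

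Pair these terms by switching the kind of the first isolated mark $v$, in some fixed order of sites. By Lemma~\ref{patch}, both members of a pair are sums over the same packings $\xi^\circ$ without faults in $[v]_{9G}$. One has the factor $b_v(\xi^\circ)$, the other has the factor $-a_v(\zeta)$, and all other factors coincide. Fix $\xi^\circ$ outside the $5\times5$ array of gadgets centered at the gadget of $v$. This fixes the other factors. What remains is a sum over all fillings of this array with given secrets and given border shares. Each filling of the central $3\times3$ array extends in the same number of ways, since the number of gadgets with given shares is constant. So $b_v$ averages to $a_v(\zeta)$, and the pair cancels.

\smallskip\noindent\emph{Step 3: new marks.}
In each remaining term, call a \emph{net} any maximal set of marked sites with pairwise distances greater than $L'$. Divide the term equally among its nets, and collect the terms by the net $D'$. All marks lie in $[D']_{L'}$. As none is isolated, for every component $\gamma'$ of $D'$ (at level $j+1$) there are at least $2|\gamma'|$ marks in $[\gamma']_{L'}$. The absence of isolated marks and the property of being a net can be checked in each $[\gamma']_{L'}$ separately, and the number of nets is a product over the components.

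\smallskip\noindent\emph{Step 4: factorization.}
Fix $\xi'$ and $D'$. By Lemma~\ref{exact} there are no terms unless all faults of $\xi'$ lie in $[D']_{4L'}$, so assume this. Call a square of $\xi'$ \emph{outer} if it misses $[D']_{4L'}$, and \emph{far} if it misses $[D']_{8L'}$. Outer squares are good and cover everything outside $[D']_{5L'}$. The complement of the far squares splits into well separated regions $U(\gamma')$, with $[\gamma']_{8L'}\subset U(\gamma')\subset[\gamma']_{9L'}$.

We are summing over those $\xi$ for which $\Dec\xi=\xi'$ and all faults lie in $[D]_{4L}$. These two conditions together are equivalent to the following.
\begin{itemize}
\item[(i)] On each outer square $\xi$ is a filling of its tile, and the fillings of adjacent outer squares match.
\item[(ii)] For each $\gamma'$, the packings $\Dec\xi$ and $\xi'$ have the same squares meeting $[\gamma']_{6L'}$, and the faults of $\xi$ in $[\gamma']_{6L'}$ lie in $[D]_{4L}$.
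\end{itemize}
Indeed, (i) is necessary by Lemma~\ref{exact}, because $\xi$ has no faults near outer squares. Conversely, (i) leaves no faults within distance $L'/2$ of a site outside $[D']_{6L'}$, so Lemma~\ref{exact} takes care of all squares not mentioned in (ii).

The factors $(1-a_v)^{-1}$ at the sites covered by $\xi'$ give the exponential in \eqref{eq:rg}. All other factors, as well as condition (ii), involve only the restrictions of $\xi$ to the regions $U(\gamma')$. Fix these restrictions. Let $k$ be the number of far squares, and let $p(\gamma')$ be the number of their sides that border $U(\gamma')$. By (F1) the far squares can be filled in $(Q_jq_j^2)^k\prod_{\gamma'}q_j^{-p(\gamma')/2}$ ways. Since $kL'^2=n^2-\sum|U(\gamma')|$, we obtain \eqref{eq:rg} with
\[
w'(\gamma',\xi')=(Q_jq_j^2)^{-|U(\gamma')|/L'^2}q_j^{-p(\gamma')/2}
\sum\frac1{\#\text{nets}}\prod_\gamma w(\gamma,\xi)\prod_{v\in C}(-a_v)\prod_u(1-a_u)^{-1}.
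\]
Here the sum runs over the sets of marks $D,C\subset[\gamma']_{L'}$ that have no isolated mark and have $\gamma'$ as a net, and over the packings of $U(\gamma')$ that satisfy (ii) and the part of (i) concerning $U(\gamma')$. The site $u$ runs over the sites of $[\gamma']_{4L'}$ not covered by $\xi'$. We put $w'(\gamma',\xi')=0$ if $\xi'$ has a fault in $[\gamma']_{10L'}\setminus[\gamma']_{4L'}$. Then $w'(\gamma',\xi')$ depends only on the squares meeting $[\gamma']_{12L'}$.

\smallskip\noindent\emph{Step 5: the size.}
The number of packings of $U(\gamma')$ and the last product are bounded by a moderate number to the power $|\gamma'|$. There are at most $18L'^2|\gamma'|$ possible marks, at least $2|\gamma'|$ of them are present, and each contributes at most $\varepsilon$ times a moderate factor. If $C_0$ is large, the total is at most $(K_j\varepsilon^2)^{|\gamma'|}$.\qed
\end{proof}

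For a translation invariant model, $\lambda(\Delta)$ depends only on the label. Such a factor is essentially a constant.

\begin{lemma}\label{flat}
Let $\lambda$ be a function of the label with $|\lambda|\le P_{j+1}^{-2}$, let $\bar\lambda$ be its mean, and let $w'$ be any model of level $j+1$. Then
\[
\exp\Big(\sum_{\Delta\in\xi'}\lambda(\Delta)\Big)W'(\xi')=e^{\bar\lambda n^2/L'^2}\,W''(\xi')
\]
for a model $w''(\gamma,\xi')=w'(\gamma,\xi')e^{\chi(\gamma,\xi')}$. Here $\chi$ is translation invariant, independent of $w'$, linear in $\lambda$, and $|\chi(\gamma,\xi')|\le C_0|\gamma|$.
\end{lemma}

\begin{proof}
Using a spanning tree, write $\lambda-\bar\lambda$ as the divergence of a flow on the torus of labels, with values of modulus at most $2$. Then $\sum(\lambda(\Delta)-\bar\lambda)$ is a sum over the sides of the squares. The two contributions of a side shared by matching squares cancel, so only sides of squares that are not good remain. Also, $\bar\lambda$ times the number of squares equals $\bar\lambda/L'^2$ times the number of covered sites. Squares that are not good and uncovered sites lie in $[D]_{4L'}$, and we assign each to the nearest component $\gamma$ of $D$. Each $\gamma$ receives $O(|\gamma|)$ squares and $O(L'^2|\gamma|)$ sites.\qed
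\end{proof}

We take $C_0$ so large that $K_j\ge P_{j+1}^2$ and $\sum_j8K_j^{-3}\le1$. The two lemmas then turn a model of size $K_j^{-4}$ into a model of size $K_j^{-6}=K_{j+1}^{-4}$, with $|\lambda|\le K_j^{-3}$. So the step can be repeated.

\section{Defects are sparse}\label{sec:sparse}

Let $z_*=K_0^{-8}$, and let $n=L_J$ with $J\to\infty$. Give each skeleton $x$ on the torus the weight $z^{\#\text{mismatches}}$, and let $Z_n(z)$ be the total weight.

\begin{proposition}\label{torus}
Let $0<z<z_*/2$. For every set $I$ of edges of the torus, the skeletons in which all edges of $I$ are mismatches have total weight at most $(ez/z_*)^{|I|}e^{o(n^2)}Z_n(z)$. The term $o(n^2)$ does not depend on $I$.
\end{proposition}

\begin{proof}
Allow each edge its own complex weight of modulus at most $z_*$. The product of these weights over the mismatches is the weight of a model of level $0$ and size $K_0^{-4}$. To see this, put $w(\gamma,\xi)=0$ unless $[\gamma]_5$ is fully covered and the endpoints of mismatches in $[\gamma]_5$ are exactly the sites of $\gamma$. Otherwise let $w(\gamma,\xi)$ be the product of the weights of the mismatches inside $\gamma$.

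First give all edges the same complex weight $z$, and apply Lemmas~\ref{rg} and~\ref{flat} for $j=0,\dots,J-2$. At level $J-1$ there are $e^{o(n^2)}$ packings, each with weight of modulus at most $(1+K_{J-1}^{-4})^{n^2}=e^{o(n^2)}$. Hence, uniformly in $|z|\le z_*$,
\begin{equation}\label{eq:upper}
|Z_n(z)|\le\exp\big(n^2\operatorname{Re}F_n(z)+o(n^2)\big),\qquad
F_n(z)=\sum_{j<J-1}\frac{\log(Q_jq_j^2)+\bar\lambda_j(z)}{L_{j+1}^2}.
\end{equation}
The functions $F_n$ are analytic, $\bar\lambda_j(0)=0$, and $|F_n(z)-F_n(0)|\le1$. So they are equicontinuous inside the disc.

Next we prove the opposite inequality for real $z\in(0,z_*/2)$. Filling one tile of $\tau_J$ level by level, we get from (F1) at least $\exp(n^2F_n(0))$ legal $n\times n$ arrays. Each has at most $2n$ mismatches on the torus, so $Z_n(1/n)\ge\exp(n^2F_n(0)-o(n^2))$. By \eqref{eq:upper} there are constants $o_n\to0$ such that
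\[
u_n=\operatorname{Re}F_n+o_n-n^{-2}\log|Z_n|
\]
is nonnegative. It is superharmonic, and $u_n(1/n)\to0$. Its mean over the disc with center $1/n$ and radius $3z_*/4$ therefore tends to zero. Thus there are points $z_n\to z$ with $u_n(z_n)\to0$. The polynomial $Z_n$ has nonnegative coefficients and degree at most $2n^2$, so $|Z_n(z_n)|\le Z_n(|z_n|)\le e^{o(n^2)}Z_n(z)$. It follows that
\begin{equation}\label{eq:lower}
Z_n(z)\ge\exp\big(n^2F_n(z)-o(n^2)\big).
\end{equation}

Finally give weight $z_*$ to the edges of $I$ and weight $z$ to the others. Repeat the iteration, but always apply Lemma~\ref{flat} with the function $\lambda$ of the translation invariant model. By induction, the two models of level $j$ agree on every $\gamma$ at distance more than $20L_j$ from $I$. Hence in any packing of level $j+1$ their values $\lambda(\Delta)$ differ for at most $4|I|$ squares, and by at most $2K_j^{-3}$. The weights $W(\xi)$ are nonnegative at every level, by \eqref{eq:rg} and induction. So we may replace the leftover factor by its upper bound $\exp(8K_j^{-3}|I|)$. The total weight is thus at most $\exp(n^2F_n(z)+|I|+o(n^2))$. Multiply by $(z/z_*)^{|I|}$ and use \eqref{eq:lower}.\qed
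\end{proof}

The factor $e^{o(n^2)}$ is removed by the following observation.

\begin{lemma}\label{amplify}
Suppose that for arbitrarily large $r$ there are $r$ events of the same probability $p$, any $k$ of which hold together with probability at most $\alpha^ke^{o(r)}$. Then $p\le\alpha$.
\end{lemma}

\begin{proof}
Let $X$ count the events that occur. For $t>0$, Jensen's inequality and the binomial expansion give $(1+t)^{pr}\le\mathbf E(1+t)^X\le(1+t\alpha)^re^{o(r)}$. Let $r\to\infty$ and then $t\to0$.\qed
\end{proof}

From now on $z=e^{-\beta}<z_*/2$ and $\delta=z\max(e/z_*,|Y|)$. Call a probability measure on configurations \emph{sparse} if, for every finite set $I$ of edges and sites, all elements of $I$ are defects with probability at most $\delta^{|I|}$.

\begin{proposition}\label{sparse}
For any $Y$ and $f$, every translation invariant Gibbs measure of $R$ is sparse. The same holds for the skeleton alone, with only mismatches prohibited.
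\end{proposition}

\begin{proof}
Consider the following measure on an $n\times n$ box. Choose $x$ with probability proportional to its torus weight. Choose $y$ uniformly on the bottom row and on the two side columns. Then fill in $y$ row by row, giving weight $1$ to the value prescribed by $f$ and weight $z$ to each other value. The normalizing factor is always $1+(|Y|-1)z$. So errors are independent of $x$ and of each other, and the probability of a pattern is proportional to $z^{\#\text{defects}}$ up to a factor $e^{O(n)}$. Consequently the restriction of any Gibbs measure to the box is at most $e^{O(n)}$ times this measure. By Proposition~\ref{torus}, every set $I$ inside the box consists of defects with probability at most $\delta^{|I|}e^{o(n^2)}$. Now apply Lemma~\ref{amplify} to order $n^2$ disjoint translates of a fixed set.\qed
\end{proof}

\section{A memory that repairs itself}\label{sec:memory}

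The memory has its own, much faster, sequence of scales. Let $j_0=0$, and let $j_{k+1}$ be the least $j>j_k$ with $L_j\ge L_{j_k}^3$. Put
\[
X_k=L_{j_k},\quad T_k=X_k^\kappa,\quad m_k=X_{k+1}/X_k,\quad \ell_0=1,\quad \ell_{k+1}=2^k,\quad h=M/8,
\]
where $\kappa$ is a constant integer. One step of a \emph{cell} of level $k$ will occupy a rectangle of width $X_k$ and height $T_k$. A \emph{colony} of $m_k$ adjacent cells, working for a \emph{period} of $m_k^\kappa$ steps, simulates one step of a cell of level $k+1$, its \emph{father}.

Fix an algorithm that enumerates the forbidden strings of $S$. A \emph{$k$-word} is a string of $\ell_k$ letters that contains no string listed during the first $k$ steps. Such words exist because $S$ is nonempty. Every $(k+1)$-word consists of one or two $k$-words.

\paragraph{States.}
A state of level $k$ consists of a \emph{register} of $O(\log^3m_k)$ bits and a \emph{content} of $X_k$ letters, which must be a concatenation of $k$-words. At each step the cell receives an \emph{input}, a color of $\tau_{j_k}$. The label $(u_1,u_2)$ in this color gives the \emph{address} $u_1\bmod m_k$ and the \emph{clock} $\lfloor u_2X_k/T_k\rfloor\bmod m_k^\kappa$. The clock selects one word of the content, called \emph{active}. The rule $f_k$ looks at the input, the active word, and the registers of the cell and its two neighbors. It produces a new register and a $k$-word that replaces the active one.

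We let $Y$ be the set of states of level $0$, and let $f$ be $f_0$ with the bottom color of $x_v$ as input. The map $\pi$ returns the single letter of the content. This defines $A=\tau_0\times Y$, $R$ and $\pi$, once the rules $f_k$ are specified.

\paragraph{Encoding.}
The father's content is the concatenation of the contents of the colony, so every cell holds $X_k/\ell_{k+1}$ of the father's words. The $i$th such words of all cells form the $i$th \emph{lane}. The \emph{checksum} of a lane is its syndrome for a Reed--Solomon code with $M$ check symbols. It has $O(\log m_k)$ bits, and two distinct lanes with the same checksum differ in at least $M$ places.

The father's \emph{record} is his register followed by the checksums of all lanes, padded to length $m_k/M$. Every cell has one \emph{store bit} in its register, and the store bits of the colony spell $M$ copies of the record. The store bits and contents make up the \emph{encoding} of the father's state. Encodings of distinct states differ in at least $M$ cells. A colony is \emph{near} a state if it agrees with the encoding in all but at most $h$ cells.

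\paragraph{The rule.}
At clock $0$ every cell saves its input. The rest of the period consists of $h+2$ \emph{sweeps}, followed by idle steps. A sweep has one \emph{round} for each lane. In the round for a given lane the colony computes the following function.
\begin{enumerate}
\item Recover the record from the store bits by majority.
\item If the lane differs in fewer than $M/2$ places from a lane with the recorded checksum, replace it by that lane.
\item Replace every entry of the lane that is not a $(k+1)$-word by the first $(k+1)$-word.
\item In the first sweep only: recover the father's input from the saved inputs, by repeated use of (F2). If his active word lies in this lane, recover the registers of his neighbors from their store bits and apply $f_{k+1}$.
\item Recompute the checksum of the lane. Output the new lane and the new store bits.
\end{enumerate}
To begin the round, every cell copies its entry of the lane into a buffer in its register. Then come $2h+1$ \emph{runs}. In a run the cells erase their work fields and copy into them their store bits, saved inputs and buffers. They fetch the store bits of the two neighboring colonies by $m_k$ shifts. Then they simulate a machine that computes the function above, using the work fields of the colony as its tape. Each cell puts its part of the output into a slot reserved for this run. To end the round, every cell takes the majority of its $2h+1$ slots and overwrites its store bit and its entry of the lane. It never writes a string that is not a $k$-word.

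All these actions are scheduled by the address and the clock, so a cell keeps no information about the stage it is in. The definition of $f_k$ refers to a program for $f_{k+1}$, and we again use Kleene's theorem to get one program for all $k$.

Consider now a row of cells whose inputs come from a $\tau_{j_k}$-array representing a legal $\tau_{j_{k+1}}$-array: at step $t$ the cell number $a$ receives the bottom color at position $(a,tT_k/X_k)$. We allow \emph{failures}, at which a cell goes to an arbitrary state instead of the prescribed one.

\begin{lemma}\label{sim}
\textup{(a)} If a colony has at most $h$ failures during a period, then at its end the colony is near some state. If it has none, the encoding is exact.

\textup{(b)} Suppose that three adjacent colonies are near some states at the start of a period and have at most $h$ failures in all during it. Then at its end the middle colony is near the state prescribed by $f_{k+1}$.

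\textup{(c)} If in \textup{(b)} the encodings are exact and there are no failures, then each letter of the middle colony keeps its initial value until it is replaced by its final value.
\end{lemma}

\begin{proof}
We start with (b). Compare the process with the ideal one, which starts from exact encodings and has no failures. The three fathers have the same clock, so they apply $f_{k+1}$ in the same round. In all other rounds a colony ignores the data of its neighbors.

Call a cell \emph{suspect} if it was wrong at the start or has had a failure since. A colony has at most $2h<M/2$ suspect cells. We show by induction on the round that the other cells have ideal store bits, contents and saved inputs; for the two side colonies this is needed only until $f_{k+1}$ is applied. A run without failures recovers the ideal record, lane and input, so it delivers the ideal output to all cells. At most $h$ runs of a round contain a failure. Hence every cell that does not fail during the round writes the ideal output. This proves the induction step. It also shows that a cell that does not fail during the last sweep ends with the ideal store bit and content. This gives (b), and (c) is a description of the ideal process.

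For (a), note that one of the last $h+1$ sweeps has no failures in the colony. Each of its rounds leaves consistent store bits and a lane of $(k+1)$-words with the right checksum, and it preserves the other lanes and checksums. So after this sweep the colony is an exact encoding of some state. The previous argument keeps it near this state until the end of the period.\qed
\end{proof}

\section{Reading the columns}\label{sec:sound}

Let $(x,y)$ be a configuration of the plane. View $x$ as a packing $\xi_0$ and put $\xi_{j+1}=\Dec\xi_j$. For every site $p$ define states $\St_k(p)$ of level $k$ as follows. Put $\St_0(p)=y_p$. Let $\St_{k+1}(p)$ be the state near which the colony $\St_k(p+aX_ke_1)$, $0\le a<m_k$, lies, or a default state if there is none.

A \emph{$k$-cell} is an $X_k\times T_k$ rectangle whose lower left corner $p$ is the corner of a square of $\xi_{j_k}$ with vertical label divisible by $T_k/X_k$. Its input is the bottom color of that square. It is \emph{correct} if the rule $f_k$ produces $\St_k(p+T_ke_2)$ from $\St_k(p)$, $\St_k(p\pm X_ke_1)$ and this input. Put
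\[
\Bx_k(p,r)=p+[-rX_k,rX_k]\times[-rT_k,rT_k].
\]

Suppose that $\xi_{j_k}$ has no faults in $\Bx_{k+1}(p,10)$. By Lemma~\ref{exact}, the packings up to $\xi_{j_{k+1}}$ have no faults in $\Bx_{k+1}(p,6)$, and each is represented there by the previous one. Since $T_{k+1}$ divides $P_{j_k}$, the labels of level $j_k$ show the position inside a $(k+1)$-cell. So the $(k+1)$-cells meeting $\Bx_{k+1}(p,4)$ are exactly the periods of colonies of $k$-cells, and the inputs are as in Lemma~\ref{sim}.

Let $E_0$ be the set of errors. Let $E_{k+1}$ be the set of sites $p$ such that $\Bx_{k+1}(p,10)$ contains either a fault of $\xi_{j_k}$, or four points of $E_k$ whose boxes $\Bx_k(\cdot,20)$ are pairwise disjoint.

\begin{lemma}\label{correct}
Every $k$-cell whose corner is not in $E_k$ is correct.
\end{lemma}

\begin{proof}
For $k=0$ this is the definition of an error. Let $p\notin E_{k+1}$. Then $E_k\cap\Bx_{k+1}(p,10)$ is covered by three boxes $\Bx_k(\cdot,40)$. By induction there are at most $3\cdot81^2\le h$ incorrect $k$-cells around $p$, and we treat them as failures. Apply Lemma~\ref{sim}(a) to the previous period of three adjacent colonies, and then Lemma~\ref{sim}(b) to the current one.\qed
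\end{proof}

Call a site $v$ \emph{$k$-clean} if $\Bx_{k+1}(v,10)$ contains no point of $E_k$ and no fault of $\xi_{j_k}$. Put $\theta_k=\eta2^{-k-1}$.

\begin{lemma}\label{clean}
If $\delta$ is small enough, then under any sparse measure each site fails to be $k$-clean with probability at most $\theta_k$, for all $k$.
\end{lemma}

\begin{proof}
Say that an event has \emph{cost} at most $p$ in a region if it is covered by events of the form ``all elements of $I$ are defects'', where the sets $I$ lie in the region and $\sum\delta^{|I|}\le p$. The cost bounds the probability. Costs add under unions, and they multiply under intersections when the regions are disjoint.

If $u$ is a fault of $\xi_{j+1}$, then $\xi_j$ has two faults in $[u]_{3L_{j+1}}$ at distance more than $8L_j$. Indeed, by Lemma~\ref{exact} it has a fault $v$ in $[u]_{5L_{j+1}/2}$. If all its faults in $[u]_{3L_{j+1}}$ were within $8L_j$ of $v$, Lemma~\ref{patch} would remove them without changing $\xi_{j+1}$, contradicting Lemma~\ref{exact}. So a fault of $\xi_j$ at $u$ has cost at most $\alpha_j$ in $[u]_{4L_j}$, where
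\[
\alpha_0=12\delta,\qquad\alpha_{j+1}=(7L_{j+1})^4\alpha_j^2.
\]
Since $\sum2^{-j}\log L_{j+1}<\infty$, we have $\alpha_j\le(C\delta)^{2^j}$ for some constant $C$.

In the same way, the event $p\in E_k$ has cost at most $p_k$ in $\Bx_k(p,20)$, where
\[
p_0=\delta,\qquad p_{k+1}=\omega_k\alpha_{j_k}+(\omega_kp_k)^4,\qquad\omega_k=441X_{k+1}T_{k+1}.
\]
We have $\log\omega_k=O(3.5^k)$, and $2^{j_k}$ is at least a positive constant times $4^k$. By induction, $p_k$ and $\alpha_{j_k}$ are at most $\exp(-4^kH)$, where $H\to\infty$ as $\delta\to0$. The probability in question is at most $\omega_k(p_k+\alpha_{j_k})$.\qed
\end{proof}

Suppose that $v$ lies in exactly one $k$-cell, and that the states at the bottom and at the top of this cell have the same letter in the column of $v$. We call it the \emph{$k$-letter} of $v$. In all other cases the $k$-letter is undefined. It is a local function of the configuration. The $0$-letter, when defined, is the letter shown by $\pi$. Lemmas~\ref{sim} and~\ref{correct} give
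\begin{equation}\label{eq:down}
\text{if $v$ is $k$-clean and has a $(k+1)$-letter, then it has the same $k$-letter.}
\end{equation}

Call a measure \emph{regular} if it is sparse and the law of its skeleton is translation invariant.

\begin{proposition}\label{sound}
Under a regular measure there is almost surely a sequence $\hat s\in S$ such that the $k$-letter of each site $(i,t)$ equals $\hat s_i$ for all large $k$. For each $k$ this equality holds with probability at least $1-\eta2^{-k}$. If the measure is also invariant under vertical translations, then almost every configuration displays $\hat s$.
\end{proposition}

\begin{proof}
If $v$ is $k$-clean, its $k$-cell is correct, so its $k$-letter is defined unless the active word covers the column of $v$. The latter event is determined by the skeleton. In a fault-free row of cells it holds for exactly $\ell_k$ out of any $X_k$ consecutive sites. By translation invariance it has probability at most $\ell_k/X_k+\theta_k$, which is summable in $k$.

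By the Borel--Cantelli lemma and \eqref{eq:down}, the $k$-letters of $v$ are almost surely defined and constant for large $k$. Their limit is the same for $v$ and $v+e_2$, because these sites lie in the same $k$-cell or in two cells with a common state. Call this limit $\hat s_i$, where $i$ is the column. By \eqref{eq:down}, the $k$-letter equals $\hat s_i$ whenever $v$ is clean at all levels from $k$ on. This gives the stated probability.

A fixed interval of columns lies inside a single word of a $k$-cell with probability tending to one, again by translation invariance. This word is a $k$-word. So a given forbidden string occurs at a given place of $\hat s$ with probability zero, and $\hat s\in S$ almost surely.

Now assume vertical invariance. By the ergodic theorem, the sites of column $i$ that are not clean at some level almost surely have a density. Suppose it exceeds $\eta$ with positive probability, and condition on this event. The conditioned measure is vertically invariant and satisfies the inequalities defining sparseness up to a constant factor. By Lemma~\ref{amplify}, applied to vertical translates, it is sparse. Lemma~\ref{clean} then bounds the expected density by $\sum\theta_k=\eta$, a contradiction. Sites that are clean at all levels show $\hat s_i$.\qed
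\end{proof}

Propositions~\ref{sparse} and~\ref{sound} prove part (a) of Theorem~\ref{main}.

\section{Every sequence is displayed}\label{sec:complete}

Let $\nu$ be a probability measure on $S$; for part (b) it is a point mass. Let $\mu_0$ be a translation invariant Gibbs measure for the skeleton alone, for instance a limit of torus measures. Choose independently a sequence $s$ with law $\nu$, a skeleton $x$ with law $\mu_0$, and a set $E_0$ that contains each site independently with probability $(|Y|-1)z/(1+(|Y|-1)z)$. The mismatches and $E_0$ together are sparse, by Proposition~\ref{sparse}. We define the sets $E_k$ and clean sites from this $E_0$.

Fix a large level $r$. The position and label of the square of $\xi_{j_r}$ covering $(0,-5T_r)$ determine a grid of $X_r\times T_r$ rectangles, namely the one that the $r$-cells would form in the absence of faults. If there is no such square, use some fixed grid. Let $t_0$ be the height of the grid line in $(-4T_r,-3T_r]$. Give each rectangle standing on this line the state of level $r$ with zero register and with its content cut from $s$. Encode these states repeatedly down to level $0$, with all unspecified fields zero. This defines $y$ on the row $t_0$. Below it let $y$ be constant. Above it let $y_{v+e_2}$ follow $f$ when $v\notin E_0$, and take a uniformly chosen different value when $v\in E_0$.

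Given $s$, the height $t_0$ and the initial row depend only on the skeleton within distance $3X_r$ of $(0,-5T_r)$. The transition probabilities of $y$ are proportional to $z^{\#\text{errors}}$, with a constant normalizing factor. So the law of $(x,y)$ has the Gibbs conditional probabilities for all subsets of $[0]_{T_r}$.

Lemma~\ref{correct} remains true for $k\le r$ and for the $k$-cells above $t_0$ that belong to the subdivision of our grid. The proof is the same, except that in the first period the exact initial encodings replace Lemma~\ref{sim}(a). Fix a site $v=(i,t)$. With probability tending to one as $r\to\infty$, it is $r$-clean, and none of the at most six $r$-cells between the row $t_0$ and $v$ has column $i$ in its active word. Then the $r$-letter of $v$ is $s_i$. Descending as in \eqref{eq:down}, we find that for every fixed $k$
\begin{equation}\label{eq:keep}
\mathbf P\big(\text{the $k$-letter of $(i,t)$ is not $s_i$}\big)\le\eta2^{-k}+o(1).
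\end{equation}

Take a weak limit of the joint laws of $(s,x,y)$ as $r\to\infty$. In the limit, $(x,y)$ has a regular Gibbs law, $s$ has law $\nu$, and \eqref{eq:keep} holds for all sites and all $k$ without the term $o(1)$. These properties are preserved by vertical translations, averages and weak limits. So we may make the joint law vertically invariant. If $\nu$ is shift invariant, we may average over horizontal translations too, shifting $s$ along with the configuration. By Proposition~\ref{sound} the configuration almost surely displays $\hat s$, and by \eqref{eq:keep} we have $\hat s=s$ almost surely. This proves (b) and (c).

\section{Final adjustments}\label{sec:adjust}

It remains to collect the inequalities used above and to check that the constants can be chosen in some order. Logarithms in this section are binary.

\begin{itemize}
\item The computation in a macro-tile of $\sigma_j$ takes time polynomial in $c+j$, while $g_j$ is proportional to $2^{c+j/4}$. For large $c$ it fits at all levels, and $g_j\ge100$.

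\item Both $N_j^2\log(L_j^2|\tau_j|+1)$ and $\log P_{j+1}$ are $O((3/2)^j)$, since $\sqrt2<3/2$. This was used in Section~\ref{sec:rg}.

\item From $cj\le\log L_j\le(c+j)^2$ and the definition of $j_{k+1}$ we get
\[
\max(2^c,X_k^2)\le m_k,\qquad X_{k+1}\le2^cX_k^{3.5}.
\]
So $\log X_k=O(3.5^k)$ and $\log X_{k+1}\ge3^kc$. Hence $j_k$ grows exponentially, $\ell_{k+1}$ divides $X_k$, and $\sum\ell_k/X_k<\infty$. Also $\log T_{k+1}\le5\kappa(c+j_k)^2$, so $T_{k+1}$ divides $P_{j_k}$ as soon as $c\ge5\kappa$.

\item The numbers $c+j_{k+1}$, $\ell_{k+1}$ and $\log m_{k+1}$ are $O(\log m_k)$. So inputs and registers of levels $k$ and $k+1$ have $O(\log^3m_k)$ bits. There are at most $X_k\le\sqrt{m_k}$ lanes, so for large $c$ the record fits into $m_k/M$ bits.

\item Apart from the call to $f_{k+1}$, the function of a round can be computed by exhaustive search in space linear in its input and in time polynomial in $m_k$. The degree depends only on $M$ and $B$. For large $c$ a period has at most $m_k$ runs, so some $\kappa$ depending only on $M$ and $B$ leaves enough time for all of them. Each rule $f_k$ performs one elementary action, selected by the clock, and is computable in time polynomial in $\log m_k$. For large $c$ the call to $f_{k+1}$ thus takes fewer than $m_k$ steps.
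\end{itemize}

We choose $\kappa$ first, then the two programs, then $c$. This fixes $A$, $R$ and $\pi$. Next we choose $C_0$, and finally, given $\eta$, the lower bound on $\beta$. The proof of Theorem~\ref{main} is complete.

\section{Final remarks}

\emph{Proof of Corollary~\ref{cor}.}
For (i), let $S$ be the Sturmian shift with the given angle. It is effectively closed and has no periodic points. The displayed sequence is an equivariant function of the configuration, so every equilibrium state factors onto the unique invariant measure of $S$, that is, onto the rotation. A periodic Gibbs measure is absolutely continuous with respect to the average of its translates, so it also displays sequences from $S$. The displayed sequence is tail measurable. Under an extremal periodic Gibbs measure it would be almost surely constant, and hence periodic.

For (ii), take $S=B^\Z$, apply part (c), and pass to an ergodic component.

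For (iii), take a nonempty effectively closed subshift without computable points, such as the shift of sequences with complex factors from~\cite{dls}. The $k$-letters are computable local functions that approximate $\hat s$ at the explicit rate of Proposition~\ref{sound}. So a computable equilibrium state would give a computable measure on $S$. By repeatedly extending a string of positive measure we could then compute a point of $S$.\qed

\medskip
The exact tie in part (c) cannot be made stable under perturbations of the energy. If a small external field is coupled to one letter, then for almost every value of the field the pressure is differentiable, and all equilibrium states show this letter with the same frequency.

Part (a) concerns translation invariant Gibbs measures and, as we have just seen, periodic ones. We do not know whether it extends to all Gibbs measures of our rule. We also leave open whether the correspondence between equilibrium states and invariant measures on $S$ can be made one-to-one.

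\end{document}
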